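\documentclass[a4paper,11pt]{article}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb,enumerate,a4wide}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\parskip\medskipamount

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\God}{\mathrm{God}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\def\tv{_{\mathrm{TV}}}

\begin{document}

\title{Cutoff for the random scramble of the $n\times n\times n$ Rubik's cube, and the asymptotics of God's number}
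\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the $n\times n\times n$ Rubik's cube scrambled by independent, uniformly chosen slice turns. We show that this Markov chain has total-variation cutoff after
\[
t_n=\frac{\kappa n^2}{4\log n}\ \text{ moves},\qquad\text{where }\kappa=\log\frac{24!}{(4!)^6}.
\]
This is the lower bound obtained by counting configurations. To our knowledge, even the order of the mixing time was open.

We also show that God's number, the number of moves needed to solve the hardest configuration, is $(1+O(\log\log n/\log n))\,t_n$. This determines the constant in the $\Theta(n^2/\log n)$ estimate of Demaine, Demaine, Eisenstat, Lubiw and Winslow.

The proofs build on an idea that Hermon and Pymar used for the interchange process: study one particle conditionally on the trajectories of the others. Here a ``particle'' is the set of six slices at a given distance from the centre.
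\end{abstract}

\section{Introduction}

The $n\times n\times n$ \emph{Rubik's cube} carries $6n^2$ stickers in six colours. It has $3n$ \emph{slices}, $n$ perpendicular to each axis, the six faces included. A \emph{move} turns one slice through $90^\circ$, $180^\circ$ or $270^\circ$. We hold the cube fixed in space and write $\cX$ for the set of colourings that can be reached from the solved one. The \emph{scramble} is the Markov chain on $\cX$ which at each step applies one of the $9n$ moves, chosen uniformly. Its stationary distribution is uniform. \emph{God's number} $\God(n)$ is the least number of moves that suffices to solve every configuration. We ask, for large $n$, how many random moves it takes to scramble the cube and how many well-chosen moves it takes to solve it.

The two questions share a lower bound. The stickers in the interior of the faces form about $n^2/4$ orbits of size $24$, and each orbit can be coloured in $24!/(4!)^6$ ways. On the other hand, $t$ moves lead to at most $(9n)^t$ configurations. So neither task can be done in fewer than $(1-o(1))t_n$ moves, where
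\[
t_n:=\frac{\kappa n^2}{4\log n},\qquad \kappa:=\log\frac{24!}{(4!)^6}=35.716\ldots
\]

For $n=3$, Rokicki, Kociemba, Davidson and Dethridge \cite{RKDD} showed by computer that $20$ face turns are necessary and sufficient. For general $n$, Demaine, Demaine, Eisenstat, Lubiw and Winslow \cite{DDELW} proved in 2011 that $\God(n)=\Theta(n^2/\log n)$. Their algorithm gains the logarithm by solving many orbits with the same moves, but it does not match the constant of the counting bound. See also \cite{Sal} for the structure of the group and for lower bounds. As far as we know, it was open whether $\God(n)/t_n$ converges.

Less is known about the scramble. For $n=3$, Qu, Rokicki and Yang \cite{QRY} found that at least $26$ random moves are needed. For large $n$ we know of no earlier upper bound of the right order. Diaconis \cite{Dia} asked the corresponding question for two planar puzzles, and both are now well understood. The order of the mixing time is found in \cite{MR} for the fifteen puzzle, with cutoff in \cite{Fif}, and in \cite{Shang} for the torus shuffle.

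Those works, like the recent proof of cutoff for the exclusion process \cite{HKS}, rest on Dirichlet forms, which control the $L_2$ distance as well. The cube cannot be treated in this way, because its $L_2$ mixing time is at least of order $n^2$.\footnote{In the terminology of \S\ref{s:not}, start from the solved cube. With probability $(1-4/n)^t$ the first $t$ moves avoid the indices $1$ and $2$. In that case the pairs $\{1,k\}$ and $\{2,k\}$ have the same colouring for every $k\ge3$, an event of stationary probability $e^{-\Omega(n)}$.}

\subsection{Results}

We write $\tmix(\eps)$ for the least $t$ such that, from every starting configuration, the law of the scramble after $t$ steps is within total-variation distance $\eps$ of uniform. Logarithms are natural, and asymptotic notation refers to $n\to\infty$.

\begin{thm}[Cutoff for the scramble]\label{T:cutoff}
For every $\eps\in(0,1)$ we have $\tmix(\eps)=(1+o(1))\,t_n$.
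\end{thm}

In particular almost every configuration can be solved in $(1+o(1))t_n$ moves. For the hardest configuration this only gives $(2+o(1))t_n$, so the next result needs its own argument.

\begin{thm}[God's number]\label{T:god}
We have
\[
\God(n)=\Big(1+O\Big(\frac{\log\log n}{\log n}\Big)\Big)\,t_n .
\]
The same estimate holds for the largest distance between two configurations, and it remains true if only quarter turns are allowed.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item A random scramble of length $t\le t_n$ has, with high probability, no solution shorter than $t-o(t_n)$. Indeed, a further $(1+o(1))t_n-t$ moves produce a nearly uniform configuration, which is at distance at least $(1-o(1))t_n$ from the solved one.
\item The implicit constants are enormous, and the theorems say nothing about $n=3$. We obtain no useful bound on the cutoff window, and no efficient algorithm for finding the solutions in Theorem~\ref{T:god}.
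\end{enumerate}
\end{rmk}

\subsection{Revealing one particle at a time}

Hermon and Pymar \cite{HP} compare the interchange process with independent random walks. Their argument uses the fact that the first $k-1$ particles move without reference to the $k$th. They condition on the whole trajectories of those particles, show that the $k$th still mixes, amplify this estimate by submultiplicativity, and add up the errors over the particles.

The cube has the same structure if the $k$th particle is taken to be the set of six slices at the $k$th distance from the centre. Almost every sticker belongs to two particles and records the order in which their turns were interleaved. In \cite{HP} the interactions between particles are the error term, whereas here they are the source of randomness. Lemma~\ref{L:one} shows that, given the trajectories of the other particles, $M$ turns of one particle supply $(1-o(1))M\log n$ units of entropy. This is the main input for Theorem~\ref{T:god}.

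For the scramble, this alone cannot give a bound better than $2t_n$, since the last particle has twice the average number of predecessors. The factor two is removed in Theorem~\ref{T:entropy}, our main technical result, by a dichotomy. If the timing of a particle can be recovered from the final colouring, then all of its entropy has reached the colouring. If it cannot, then the stickers it shares with later particles are nearly uniform. The second alternative relies on a submultiplicative inequality for entropy (Lemma~\ref{L:goursat}), which holds because $A_{24}$ is simple and non-abelian.

We borrow several other ideas.
\begin{itemize}
\item Conditioning on the trajectories of other cards is also used for the Thorp shuffle \cite{MRS,OAI}.
\item Our collision estimates follow the leftover hash lemma \cite{ILL}, and one seed is reused for many sources as in \cite{NZ}.
\item The set of recoverable timings is chosen by a maximality argument modelled on \cite{GLMWZ}. Correlations are removed by extra random observations, as in \cite{Mon,RT}.
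\item Lemma~\ref{L:goursat} is an entropic form of the argument of Goursat and Hall on subdirect products of simple groups \cite{Hall}, with conditionally independent copies used as in \cite{Tao}.
\item The construction in Section~\ref{s:god} is in the spirit of Lupanov's sharp bound for Boolean circuits \cite{Lup}.
\end{itemize}
We prove the versions we need, assuming only standard facts about entropy and permutations.

\section{Preliminaries}

\subsection{Notation and basic definitions}\label{s:not}

Throughout, $n$ is large, $[k]=\{1,\dots,k\}$, and $c,C$ are positive absolute constants. We write $\cL[Y]$ for the law of $Y$ and $u$ for uniform distributions. In a product of moves, later moves stand on the left.

\paragraph{The cube.} Put $d=(n-1)/2$. The \emph{cubies} are the points of $\{-d,-d+1,\dots,d\}^3$ with some coordinate equal to $\pm d$. Let $d_1,\dots,d_N$ be the coordinate values in $(0,d)$, so that $N=\lfloor n/2\rfloor-1$. The $18$ moves of the slices at distance $d_k$ from the origin have \emph{index} $k$. The moves of the faces, and of the middle slices if $n$ is odd, have index $0$.

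The \emph{frame} consists of the cubies with all coordinates in $\{0,\pm d\}$. Only moves of index $0$ affect it, and we write $\cX_0$ for its set of reachable colourings. The rotation group $\mathsf O$ of the cube acts freely on the remaining cubies. Its orbits, of size $24$, are called \emph{clusters}. A move acts on each cubie as an element of $\mathsf O$. Hence moves preserve clusters, and within a cluster the position of a cubie determines its orientation. Let $\Omega_{\mathcal C}$ be the set of colourings of a cluster $\mathcal C$ obtained from the solved one by permuting its cubies. If these cubies carry one sticker each, then $|\Omega_{\mathcal C}|=e^\kappa$ and the even permutations act transitively on $\Omega_{\mathcal C}$.

The \emph{type} of a cluster is the set of $k\in[N]$ such that $\pm d_k$ occurs among its coordinates. A cluster is affected only by moves whose index is $0$ or belongs to its type. There are two or three clusters of type $\{k\}$. Exactly one of them consists of edge cubies, and a quarter turn of index $k$ acts on it as a $4$-cycle.

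The \emph{pair} $\{i,k\}$ is the set of $48$ cubies obtained from $(d_i,d_k,d)$ by permuting coordinates and changing signs. It is the union of two clusters, mirror images of each other. With this labelling, the action of the moves on a pair does not depend on $i$, $k$ or $n$. We write $\Sigma$ for the set of colourings of a pair, and
\[
|\Sigma|=e^{2\kappa},\qquad \Gamma:=S_{24}\times S_{24},\qquad G:=A_{24}\times A_{24}.
\]
Moves act on a pair as elements of $\Gamma$, and $G$ is transitive on $\Sigma$. Call an element of $G$ \emph{generic} if neither of its components is the identity. As $A_{24}$ is simple and non-abelian, a normal subgroup of $G$ that contains a generic element equals $G$.

\paragraph{Entropy.} We write $H$ for entropy and $I$ for mutual information. If $Y$ takes values in a finite set $\Omega$ determined by $Z$, its \emph{deficiency} is
\[
\Delta(Y\mid Z):=\EE\log|\Omega|-H(Y\mid Z)\ge0 .
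\]
When $Y$ is a product of moves acting on a set $V$ of pairs, the conditioning will always determine its coset of $G^V$ in $\Gamma^V$, and $\Omega$ is this coset. Deficiency obeys the chain rule, is convex in the joint law, and satisfies $\Delta(Y\mid Z,Z')=\Delta(Y\mid Z)+I(Y;Z'\mid Z)$. If $|\Omega|$ is constant and $Y'$ is a conditionally independent copy of $Y$ given $Z$, then Jensen's inequality gives
\begin{equation}\label{e:coll}
\Delta(Y\mid Z)\le\log\big(|\Omega|\,\PP[Y=Y']\big).
\end{equation}
The \emph{total correlation} is $\TC(Y_1,\dots,Y_K):=\sum_wH(Y_w)-H(Y_1,\dots,Y_K)$. It does not increase when variables are dropped, grouped, or replaced by functions of themselves. The \emph{surprisal} of $Y$ given $\cG$ is minus the logarithm of the conditional probability, given $\cG$, of the value that $Y$ takes.

We use two more standard inequalities. For probability measures $\PP\ll\QQ$,
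\begin{equation}\label{e:plus}
\EE_\PP\Big(\log\frac{d\PP}{d\QQ}\Big)_+\le D_{\mathrm{KL}}(\PP\,\|\,\QQ)+1 .
\end{equation}
If $Y_1,\dots,Y_{j-1}$ are $\cG_j$-measurable for each $j$, then for any probability measures $\mu_j$,
\begin{equation}\label{e:hybrid}
\Big\|\cL[(Y_j)_j]-\bigotimes_j\mu_j\Big\|\tv\le\sum_j\EE\big\|\cL[Y_j\mid\cG_j]-\mu_j\big\|\tv .
\end{equation}

\subsection{Graphical construction}\label{s:graph}

Let each move occur at the times of an independent Poisson process of rate $1/\log n$. The moves of index $k$, with their times, form the \emph{stream} $\omega_k$. The intervals $(j,j+1]$ with $j$ an integer are \emph{cells}, and all time intervals below are unions of cells. For such an interval $J$, let $g_{ik}(J)\in\Gamma$ be the permutation of the pair $\{i,k\}$ produced during $J$. It is a function of $\omega_0,\omega_i,\omega_k$.

For $k\ge1$, a cell $(j,j+1]$ is \emph{free} for $k$ if it contains exactly one move of index $k$ and none of index $0$. Write the time of this move as $j+(\tau-\phi)/n$, with $\tau\in[n]$ and $\phi\in[0,1)$. The vector of these integers $\tau$ is the \emph{timing} $\tau_k$, and $\tau_{k,J}$ is its restriction to $J$. All the remaining information in $(\omega_0,\omega_k)$ is the \emph{skeleton} $S_k$. Given the skeletons, the entries of the timings are independent and uniform on $[n]$. The skeleton $S_k$ determines the order of the moves of indices $0$ and $k$, and hence the colouring of the frame and of the clusters of type $\{k\}$ at integer times.

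Let $F\le\Gamma$ be the group generated on a pair $\{i,k\}$ by the moves of indices $0$ and $k$. Fix face moves and moves of index $k$, say $v_1,\dots,v_\ell$, whose partial products $v_j\cdots v_1$ exhaust $F$. Here $\ell$ is an absolute constant. A \emph{tour} is a run of $2\ell$ cells in which the only skeleton move in the $(2j-1)$th cell is $v_j$, and the even cells contain no skeleton move. A skeleton is \emph{rich} on $J$ if every $W:=\lceil\log^{\ell+2}n\rceil$ consecutive cells of $J$ contain a tour.

A given run is a tour with probability at least $c\log^{-\ell}n$. A given cell is free with probability $(18+O(1/\log n))/\log n$. By independence of the cells and Chernoff's bound, if $|J|\asymp n$ then with probability at least $1-n^{-20}$,
\begin{equation}\label{e:regular}
S_k\text{ is rich on }J,\text{ and its number }M\text{ of free cells in }J\text{ satisfies }M\log n=(18+o(1))|J| .
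\end{equation}

In Section~\ref{s:god} we also use deterministic skeletons, in which only some of the eligible cells are declared free, and streams with other rates. Call a Poisson stream of index $i\ge1$ \emph{admissible} if its total rate is at most $1$, inverse moves have equal rates, and each half turn has rate at least $\log^{-3}n$. The streams defined above are admissible.

\subsection{Some auxiliary results}

The first lemma is the commutator trick familiar to cubers, cf.\ \cite{DDELW}. We need to know which moves it uses.

\begin{lemma}\label{L:3cycle}
Let $\mathcal C$ be a cluster of type $\{i,k\}$, where $k=i$ is allowed. Every even permutation of $\mathcal C$, extended by the identity to all other stickers, is a product of $O(1)$ commutators $bgbg^{-1}$, where $b$ is a half turn of index $i$ and $g$ is a product of three moves with indices in $\{0,k\}$.
\end{lemma}

\begin{proof}
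Choose $p=(x,y,d)\in\mathcal C$ with $x=d_i$. Let $f$ be a quarter turn of the top face such that the first coordinate $x'=\pm y$ of $fp$ differs from $x$. Let $b$ be the half turn of the slice with first coordinate $x$, and let $s$ be a quarter turn of the slice with first coordinate $x'$. Put $g_j=f^{-1}s^jf$ for $j=1,2$.

The only cubie in the slice of $b$ that $f$ sends into the slice of $s$ is $p$. So the supports of $b$ and $g_j$ meet exactly in $p$, and $bg_jbg_j^{-1}$ is a $3$-cycle on $\{p,bp,g_jp\}$. Moreover $g_jp=s^jfp$, because $s^jfp$ is not in the top face.

Consider these two $3$-cycles and their conjugates by $\mathsf O$, which have the same form. Join two cubies if they lie on a common one. The component of $p$ is preserved by $\bar s\bar f$ and $\bar s^2\bar f$, where $\bar s,\bar f\in\mathsf O$ are the rigid rotations underlying $s,f$. These two elements generate $\mathsf O$, so the component is all of $\mathcal C$. A connected family of $3$-cycles generates the alternating group, and this group has bounded order.
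\end{proof}

It follows that
\begin{equation}\label{e:product}
\cX=\cX_0\times\prod_{\mathcal C}\Omega_{\mathcal C},\qquad\text{and so}\qquad\log|\cX|=\kappa n^2/4+O(n).
\end{equation}
Indeed, to reach a given element of the product we first arrange the frame. We then correct the parity of each edge cluster by a quarter turn of its index, and finally apply Lemma~\ref{L:3cycle} to each cluster.

For the next two lemmas, fix a skeleton of index $k$ which is rich on $J$ and has $M\ge n/\log^3n$ free cells in $J$. Call two timings $\tau,\tau'\in[n]^M$ \emph{far} if $\|\tau-\tau'\|_1\ge nW^3\log^5n$. Every timing is far from some other timing. An $\ell^1$ ball of radius $R$ in $\mathbb Z^M$ has at most $(2e(1+R/M))^M$ points, so there is an absolute constant $C_1\ge1$ such that
\begin{equation}\label{e:near}
\text{for each }\tau,\text{ at most }(\log n)^{C_1M}\text{ timings are not far from }\tau .
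\end{equation}

\begin{lemma}\label{L:two}
Let $\tau,\tau'$ be far. Let $g,g'$ be the corresponding values of $g_{ik}(J)$, computed with the same admissible stream $\omega_i$. Then $|G|\,\PP[g=g']\le1+n^{-21}$, and for all $x,x',y,y'\in\Sigma$,
\[
\big|\,|\Sigma|^2\,\PP[gx=y,\ g'x'=y']-1\big|\le n^{-21}.
\]
\end{lemma}

\begin{proof}
It suffices to show that the law of $(g,g')$ is within $e^{-c\log^2n}$, in $\ell^2(\Gamma^2)$, of its average over the cosets of $G^2$.

Let $g_t,g'_t$ be the two products up to time $t\in J$, and let $a_t,a'_t\in F$ be the products of the skeleton moves alone. The process $(a_t^{-1}g_t,\,a_t'^{-1}g'_t)$ does not change at skeleton moves. When a move $b$ of $\omega_i$ occurs, it is multiplied on the left by $(a_t^{-1}ba_t,\,a_t'^{-1}ba'_t)$. It is therefore a time-inhomogeneous random walk on $\Gamma^2$. Its generator $-A_t$ is symmetric, satisfies $0\le A_t\le2$, and preserves the space $\cH$ of functions that sum to zero on each coset of the normal subgroup $G^2$. We must show that the evolution over $J$ has norm at most $e^{-c\log^2n}$ on $\cH$.

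Cut $J$ into segments of between $W$ and $2W$ cells. Consider a segment in which the largest difference between corresponding entries of $\tau$ and $\tau'$ is $n\theta>0$. Let $\Lambda$ be the group generated by the multipliers which come from half turns and are in force for time at least $\theta$ in this segment. We claim that $\Lambda\supseteq G^2$.

On the even cells of a tour, $a_t=a'_t$ takes every value in $F$. So $\Lambda$ contains $(\gamma^{-1}b\gamma,\gamma^{-1}b\gamma)$ for all $\gamma\in F$ and all half turns $b$ of index $i$. By Lemma~\ref{L:3cycle} it contains $(z,z)$ for all $z\in G$. Next, for a time $\theta$ inside one free cell we have, say, $a_t=s\gamma$ and $a'_t=\gamma$, where $s$ is a move of index $k$. Choose $b$ with axis perpendicular to that of $s$. The slices of $b$ and $s$ share exactly one cubie of each of the two clusters, so $z_0=\gamma^{-1}s^{-1}bsb\gamma$ is a $3$-cycle on each cluster. Now $(z_0,1)\in\Lambda$, so $\{z\in G:(z,1)\in\Lambda\}$ is a normal subgroup of $G$ containing a generic element. This proves the claim.

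There are only boundedly many subsets of $\Gamma^2$. Hence the claim gives, with the integral taken over the segment,
\[
\int\langle f,A_tf\rangle\,dt\ge c\,\theta\log^{-3}n\,\|f\|^2\qquad(f\in\cH).
\]
Let $f_t$ solve $\dot f_t=-A_tf_t$ on the segment, starting from $f$. The loss of squared norm over the segment is $D=2\int\langle f_t,A_tf_t\rangle\,dt$. Since $\|A_tf_t\|^2\le2\langle f_t,A_tf_t\rangle$, Cauchy--Schwarz gives $\|f_t-f\|^2\le2WD$. Thus
\[
\int\langle f,A_tf\rangle\,dt\le\int\big(2\langle f_t,A_tf_t\rangle+4\|f_t-f\|^2\big)\,dt\le17W^2D .
\]
So the segment contracts $\cH$ by a factor $\exp(-c\theta W^{-2}\log^{-3}n)$. These factors multiply, and the sum of $\theta$ over the segments is at least $\|\tau-\tau'\|_1/(2Wn)\ge\frac12W^2\log^5n$.
\end{proof}

We can now describe one particle conditionally on the trajectories of the others.

\begin{lemma}\label{L:one}
Let $V$ be a set of at most $n$ positive indices other than $k$, with independent admissible streams $\omega_V$. Let $\tau$ be an independent uniform timing and let $g_\tau=(g_{ik}(J))_{i\in V}$. Put $\alpha=(n^{-1}\log^{C_1}n)^M$.
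\begin{enumerate}[(a)]
\item We have $\Delta(g_\tau\mid\omega_V)\le\log(2+\alpha|G|^{|V|})$.
\item Let $x\in\Sigma^V$ be random, independent of $(\tau,\omega_V)$, with all atoms at most $A|\Sigma|^{-|V|}$. If $A\alpha\le n^{-20}$, then $\EE\|\cL[g_\tau x\mid\omega_V]-u\|\tv\le n^{-10}$.
\item Fix $x,y\in\Sigma^V$. If $\alpha|\Sigma|^{|V|}\le n^{-20}$, then with probability at least $1-6n^{-20}$ over $\omega_V$ some timing $\tau$ satisfies $g_\tau x=y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau'$ be an independent copy of $\tau$. By \eqref{e:near}, the two fail to be far with probability at most $\alpha$. Given $\tau,\tau'$, the coordinates of $(g_\tau,g_{\tau'})$ indexed by different $i\in V$ are independent. Also $(1+n^{-21})^{|V|}\le1+2n^{-20}$. Part (a) now follows from Lemma~\ref{L:two} and \eqref{e:coll}.

For (b), let $x'$ be an independent copy of $x$. Given any $\tau,\tau',\omega_V$, the probability that $g_\tau x=g_{\tau'}x'$ is at most $A|\Sigma|^{-|V|}$. Use this when the timings are not far, and Lemma~\ref{L:two} when they are. By Cauchy--Schwarz,
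\[
4\,\EE\|\cL[g_\tau x\mid\omega_V]-u\|\tv^2\le|\Sigma|^{|V|}\,\PP[g_\tau x=g_{\tau'}x']-1\le2n^{-20}+A\alpha\le3n^{-20}.
\]

For (c), let $\xi=|\Sigma|^{|V|}\,\PP[g_\tau x=y\mid\omega_V]$. Every timing has a far partner, so summing over $y'$ in Lemma~\ref{L:two} shows that $|\Sigma|^{|V|}\,\PP[g_\tau x=y\mid\tau]$ lies between $1-n^{-20}$ and $1+2n^{-20}$. Hence $\EE\xi\ge1-n^{-20}$. Splitting according to whether $\tau,\tau'$ are far gives $\EE\xi^2\le(1+2n^{-20})(1+\alpha|\Sigma|^{|V|})$. Therefore $\PP[\xi=0]\le\EE(\xi-1)^2\le6n^{-20}$.
\end{proof}

The stickers outside the pairs are easier to handle.

\begin{lemma}\label{L:thin}
Run the graphical construction for time $\Theta(n)$ from any configuration. Given $\omega_0$ and the times of the moves of index $k\ge1$, the final colouring of the clusters of type $\{k\}$ is within expected total-variation distance $n^{-10}$ of uniform. The same holds for the frame, given the number of moves of index $0$.
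\end{lemma}

\begin{proof}
Consider functions on the colourings of the clusters of type $\{k\}$, and let $P$ be the average of the $18$ moves of index $k$. If $\|Pf\|=\|f\|$, then by strict convexity all $18$ translates of $f$ are equal. Comparing a quarter turn with its square shows that they equal $f$.

Let $P^*=\prod_\phi\phi^{-1}P\phi$, where $\phi$ runs, in some order, over the group generated on these clusters by the moves of index $0$. If $\|P^*f\|=\|f\|$, then $f$ is invariant under all conjugates by such $\phi$ of the moves of index $k$. These generate a subgroup which is normalised by the moves of indices $0$ and $k$. It contains the commutators of Lemma~\ref{L:3cycle} and an element that is odd on the edge cluster, so it is transitive on the colourings. Hence $P^*$ has norm at most $1-c$ on functions of mean zero.

Given the conditioning, the law evolves by a product of permutations and copies of $P$. The operator $P^*$ is a word of bounded length in these factors. Each of $\Theta(n)$ disjoint runs of cells spells this word independently, with probability at least $\log^{-C}n$. So the expected norm of the product on functions of mean zero is at most $e^{-\sqrt n}$.

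For the frame, the same convexity argument shows that the average of the moves of index $0$ has norm at most $1-c$ on functions of mean zero. The number of these moves is Poisson with mean $\Theta(n/\log n)$.
\end{proof}

\section{Proof of the entropy bound: Theorem~\ref{T:entropy}}

The dynamics of the pairs in \S\ref{s:graph} make sense for any number $N$ of positive indices, and in this section $N$ is a free parameter. Let $X_{ik}\in\Sigma$ be the colouring of the pair $\{i,k\}$ at an integer time $L$. For $V\subseteq[N]$ we write $X_V$ for the colourings of the pairs inside $V$, and $X_{k,V}=(X_{ik})_{i\in V}$. Let $X=X_{[N]}$, and let $S$ be the collection of all skeletons up to time $L$.

\begin{thm}[Entropy bound]\label{T:entropy}
If $n/3\le N\le n$ and $\kappa N\le18L\le3\kappa N$, then $\Delta(X\mid S)=o(n^2)$, uniformly in $N$, $L$ and the initial colouring.
\end{thm}

We begin with two lemmas about random elements of powers of $G$. A subscript denotes restriction to a set of coordinates.

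\begin{lemma}\label{L:goursat}
There are absolute constants $\theta<1$ and $C$ with the following property. Let $U,U'$ be disjoint finite sets, and let $U=D_1\cup\dots\cup D_q$ be a partition into $q\ge1$ possibly empty parts. For any random elements $Y,v,a$ of $G^{U\cup U'}$,
\[
\Delta(avY)\le\theta\,\Delta(Y)+C\cE,\qquad\text{where}\quad\cE=\Delta(a_U)+\sum_{l=1}^q\Delta(v_{D_l\cup U'})+q\,\TC(Y,v,a).
\]
\end{lemma}

\begin{proof}
Write $T=\TC(Y,v,a)$. Let $v'$ be a conditionally independent copy of $v$ given $(v_{U'},a,Y)$, and put
\[
x=avY,\qquad x'=av'Y,\qquad\zeta=v'v^{-1},\qquad\xi=a\zeta a^{-1}.
\]
Then $x'=\xi x$, and $\xi$ is the identity on $U'$. The idea is that if $x$ has little more entropy than $Y$, then its law is almost invariant under $\xi$, which is a random conjugate in each coordinate of $U$.

We have $I(v';a,Y\mid v)\le I(v;a,Y\mid v_{U'})\le T$. It follows that $I(Y;a,v,v')\le2T$ and $I(a;v,v')\le2T$. By the symmetry between $v$ and $v'$,
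\begin{equation}\label{e:iota}
\iota:=I(x;a,v,v')=I(x';a,v,v')=H(x)-H(Y\mid a,v,v')\le\Delta(Y)-\Delta(x)+2T .
\end{equation}
Order the coordinates with $U'$ first. Let $p_i$ be the law of $x_i$ given $x_{<i}$, let $p'_i$ be the law of $x'_i$ given $x'_{<i}$, and let $\tilde p_i$ be the law of $x_i$ given $(x_{<i},a,v,v')$. The law of $x'_i$ given $(x'_{<i},a,v,v')$ is then the translate $\xi_i\tilde p_i$. By the chain rule and Pinsker's inequality, both $\sum_i\EE\|\tilde p_i-p_i\|_2^2$ and $\sum_i\EE\|\xi_i\tilde p_i-p'_i\|_2^2$ are at most $2\iota$. Hence
\begin{equation}\label{e:inv}
\sum_{i\in U}\EE\|a_i\zeta_ia_i^{-1}p_i-p'_i\|_2^2\le8\iota .
\end{equation}

For generic $z\in G$ and probability vectors $p,p'$ on $G$,
\begin{equation}\label{e:class}
\frac1{|G|}\sum_{g\in G}\|gzg^{-1}p-p'\|_2^2\ge c\,\|p-u\|_2^2 .
\end{equation}
Indeed, the left side is at least the variance of $gzg^{-1}p$ for uniform $g$, which is a quadratic form in $p-u$. It vanishes only if $p$ is invariant under all $z_1^{-1}z_2$ with $z_1,z_2$ conjugate to $z$. These elements generate a normal subgroup containing a generic element, so in that case $p=u$.

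For $i\in U$, let $\cG_i$ be generated by $x,v,v'$ and the $a_j$ with $j\in U$, $j<i$. Then $p_i,p'_i,\zeta_i$ are $\cG_i$-measurable. The conditional law of $a_i$ given $\cG_i$ is either at least $u/2$ everywhere, or has deficiency at least $c$. The expected number of $i$ in the second case is therefore at most
\[
C\,\Delta(a_U\mid x,v,v')\le C\big(\Delta(a_U)+2T+\iota\big).
\]
In the first case we apply \eqref{e:class} conditionally on $\cG_i$. Together with \eqref{e:inv} this gives
\begin{equation}\label{e:generic}
\sum_{i\in U}\EE\big[\|p_i-u\|_2^2;\ \zeta_i\text{ is generic}\big]\le C(\iota+\cE).
\end{equation}

We next remove the restriction to generic $\zeta_i$. The law of $\zeta_i$ given $x$ either gives mass at least $1/2$ to the generic elements, or has deficiency at least $c$. For each part $D_l$,
\[
\sum_{i\in D_l}\Delta(\zeta_i\mid x)\le\Delta(\zeta_{D_l}\mid a,v,Y)=\Delta(v_{D_l}\mid v_{U'},a,Y)\le\Delta(v_{D_l\cup U'})+T .
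\]
So the expected number of $i\in U$ in the second case is at most $C\cE$. As $p_i$ is a function of $x$, \eqref{e:generic} yields
\[
\Delta(x_U\mid x_{U'})\le|G|\sum_{i\in U}\EE\|p_i-u\|_2^2\le C(\iota+\cE).
\]
Finally, $\Delta(x_{U'})\le\Delta(v_{U'}\mid a,Y)\le\cE$. With \eqref{e:iota} we obtain $\Delta(x)\le C(\Delta(Y)-\Delta(x))+C'\cE$, and the lemma follows with $\theta=C/(C+1)$.
\end{proof}

In the next lemma it is essential that $K$ does not depend on $q$.

\begin{lemma}\label{L:amplify}
For every $r\ge2$ and $\eps>0$ there is an integer $K\ge1/\eps$ with the following property. Let a finite set $V$ be partitioned into \emph{classes} $U_1,\dots,U_r$, and also into \emph{blocks} $D_1,\dots,D_q$. Let $Y_1,\dots,Y_K$ be random elements of $\Gamma^V$, each lying in a fixed coset of $G^V$, and put
\[
\cE=\TC(Y_1,\dots,Y_K)+\sum_{w,j}\Delta(Y_{w,U_j})+\sum_{w,l,l'}\Delta(Y_{w,D_l\cup D_{l'}}).
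\]
Then $\Delta(Y_K\cdots Y_1)\le\eps|V|+O(\cE)$, where the implicit constant depends only on $r,\eps,q$.
\end{lemma}

\begin{proof}
Choose fixed elements $c_w$ in the coset of $Y_w\cdots Y_1$, with $c_0=1$. Replacing $Y_w$ by $c_w^{-1}Y_wc_{w-1}$, we may assume that all $Y_w$ lie in $G^V$.

Call a product of consecutive $Y_w$ a \emph{run}. Any three disjoint runs have total correlation at most $\cE$. Fix an integer $t$, and let $Y,v^1,a^1,\dots,v^t,a^t$ be consecutive runs. Apply Lemma~\ref{L:goursat} $t$ times on $U\cup U'$, with parts $D_l\cap U$. On this set of coordinates we obtain
\begin{equation}\label{e:iterate}
\Delta(a^tv^t\cdots a^1v^1Y)\le\theta^t\Delta(Y)+C\max_{s\le t}\Big[\Delta(a^s_U)+\sum_l\Delta\big(v^s_{(D_l\cap U)\cup U'}\big)\Big]+O(\cE).
\end{equation}

First let $U$ be a class, let $U'=D$ be a subset of a block disjoint from $U$, and let all the runs have length one. The bracket is $O(\cE)$, and on $U\cup D$ we have $\Delta(Y)\le|D|\log|G|+\cE$. So every run $v$ of length $2t+1$ satisfies
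\begin{equation}\label{e:classblock}
\Delta(v_{U\cup D})\le\theta^t|D|\log|G|+O(\cE).
\end{equation}

Now put $K_1=1$ and $K_{j+1}=1+t(2t+1+K_j)$. We claim that every run of length $K_j$ has deficiency at most $\delta_j|V|+O(\cE)$ on $U_1\cup\dots\cup U_j$, where $\delta_1=0$ and $\delta_{j+1}=C'(\delta_j+\theta^t)$ for an absolute constant $C'$. This is clear for $j=1$. For the inductive step, use \eqref{e:iterate} with $U=U_1\cup\dots\cup U_j$ and $U'=U_{j+1}$. Take $Y$ of length one, the $v^s$ of length $2t+1$ and the $a^s$ of length $K_j$. By \eqref{e:classblock}, the sum over $l$ is at most $\theta^t|V|\log|G|+O(\cE)$, and the claim follows.

It remains to choose $t\ge1/\eps$ so large that $\delta_r\le\eps$, and to take $K=K_r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:entropy}]
Fix $\eps\in(0,1/2)$. We show that $\Delta(X\mid S)\le C\eps n^2$ for large $n$. In this proof the constants in $O(\cdot)$ and $o(\cdot)$ may depend on $\eps$, while $C$ remains absolute.

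Let $r=\lceil5/\eps^2\rceil$, take $K$ from Lemma~\ref{L:amplify}, and put $m=K^{1+\lceil K/\eps\rceil}$. Cut $(0,L]$ into $m$ intervals whose lengths differ by at most one. We regard them as the \emph{leaves} of a $K$-ary tree of intervals. Put
\[
h:=18L/m\ge\kappa N/m .
\]
By \eqref{e:regular}, with probability $1-O(n^{-20})$ the timing $\tau_{i,w}$ of index $i$ in leaf $w$ is uniform, given $S$, on a set of size $e^{(1+o(1))h}$.

\emph{Step 1: recoverable and hidden timings.} Consider random sets $\cA\subseteq[N]\times[m]$ which are functions of the streams, and write $\tau_\cA=(\tau_{i,w})_{(i,w)\in\cA}$. Choose $\cA$ to maximise, up to an additive error $1$,
\[
\eps h\,\EE|\cA|-H(\tau_\cA\mid X,S,\cA).
\]
Comparison with the empty set gives
\begin{equation}\label{e:recover}
H(\tau_\cA\mid X,S,\cA)\le\eps h\,\EE|\cA|+1 .
\end{equation}
Let $\cF=\sigma(X,S,\cA,\tau_\cA)$, and let $\cB$ be another such random set, disjoint from $\cA$. Since $H(\cA)\le Nm$, comparison with $\cA\cup\cB$ gives
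\begin{equation}\label{e:dense}
H(\tau_\cB\mid\cF,\cB)\ge\eps h\,\EE|\cB|-Nm-1 .
\end{equation}

For a fixed $P\subseteq[N]$, let $\cB_P$ be the set of $(i,w)\notin\cA$ such that $\tau_{i,w}$ has surprisal less than $\eps h/2$ given $\cF$ and $(\tau_j)_{j\in P}$. Given this information, each such $\tau_{i,w}$ has at most $e^{\eps h/2}$ possible values. Also $H(\tau_j\mid S)\le18L=mh$. Hence the left side of \eqref{e:dense} for $\cB_P$ is at most $mh|P|+\frac12\eps h\,\EE|\cB_P|$, and so
\begin{equation}\label{e:BP}
\EE|\cB_P|\le2m|P|/\eps+O(1).
\end{equation}

Assign the indices independently and uniformly to $r$ classes. Call $(i,w)$ \emph{hidden} if $\tau_{i,w}$ has surprisal at least $\eps h/2$ given $\cF$ and the timings of the other members of the class of $i$. Let $\cU$ be the set of hidden $(i,w)$. The other members of the class of $i$ are distributed as a random set $P$ of density $1/r$, conditioned on the event $i\notin P$, which has probability at least $1/2$. By \eqref{e:BP}, the expected number of $(i,w)$ outside $\cA\cup\cU$ is thus at most $4mN/(\eps r)+O(1)$. We may therefore fix classes $U_1,\dots,U_r$ such that
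\begin{equation}\label{e:AU}
\EE|\cA|+\EE|\cU|\ge(1-\eps)Nm .
\end{equation}

\emph{Step 2: choice of an interval and of an order.} Say that a node of the tree is \emph{full} for $i$ if each of its $K$ children contains a leaf $w$ with $(i,w)\in\cU$. Among the nodes of depth $j$, let $f_j$ be the fraction that are full for $i$, and let $p_j$ be the fraction that contain at least one such leaf. Then $p_{j+1}\le p_j-(p_j-f_j)/K$. So the average of $p_j-f_j$ over $1\le j\le\lceil K/\eps\rceil$ is at most $\eps$. Also $p_j\ge|\{w:(i,w)\in\cU\}|/m$.

Summing over $i$, we find a deterministic node $J$ of depth at least one such that
\[
B:=\{i:J\text{ is full for }i\}
\]
satisfies $\EE|B|\ge\EE|\cU|/m-\eps N$. In a random order, an index has $(N-1)/2$ successors on average. By \eqref{e:AU} we may thus renumber the indices so that, with $B_k=B\cap[k-1]$,
\begin{equation}\label{e:order}
\sum_{k=1}^N\EE\big|[k-1]\setminus B_k\big|\le\frac N2\Big(\frac{\EE|\cA|}m+2\eps N\Big).
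\end{equation}

\emph{Step 3: adding one particle.} Let $\tau_{\cA,i}$ be the part of $\tau_\cA$ with index $i$, and put
\[
Z_k^-=\big(\omega_0,\ \cA,\ (S_i,\tau_{\cA,i})_{i<k},\ X_{[k-1]}\big),\qquad Z_k=(Z_k^-,\cU),\qquad\iota_k=I(\omega_k;\cA,\cU,\omega_0,\dots,\omega_{k-1}).
\]
The streams are independent, so $\sum_k\iota_k\le H(\cA,\cU)\le2Nm$. Thus $\iota_k\le2m/\eps$ for all but $\eps N$ values of $k$. We claim that for these $k$,
\begin{equation}\label{e:row}
\Delta(X_{k,B_k}\mid Z_k,\omega_k)\le C\eps n .
\end{equation}

Let $J_1,\dots,J_K$ be the children of $J$. Let $J_0$ and $J_{K+1}$ be the parts of $(0,L]$ before and after $J$. Put $Y_w=(g_{ik}(J_w))_{i\in B_k}$ for $0\le w\le K+1$. Let $\PP$ be the true law of $(\cA,\cU,\omega_0,\dots,\omega_k)$, and let $\QQ$ be the law obtained by resampling $\omega_k$ independently of the rest. Then $D_{\mathrm{KL}}(\PP\|\QQ)=\iota_k$.

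A \emph{probe} is a fresh independent stream of index $k$, together with the values of $Y_0,\dots,Y_{K+1}$ that it would produce in place of $\omega_k$. Let $\Pi_p$ consist of $p$ probes, where $p\le\sqrt n$ is chosen below, and put
\[
Z=(Z_k,\ \Pi_p,\ S_k,\ \tau_{k,J_0},\ \tau_{k,J_{K+1}}).
\]
Then $Z$ determines $B_k$ and the cosets of all the $Y_w$. Partition $[N]$ into $q=q(\eps)$ deterministic blocks $D_l$ with $2|D_l|\log|G|\le h/2$. Intersecting classes and blocks with $B_k$, define
\[
\cE=\TC(Y_0,\dots,Y_{K+1}\mid Z)+\sum_{w=1}^K\sum_j\Delta(Y_{w,U_j}\mid Z)+\sum_{w=1}^K\sum_{l,l'}\Delta(Y_{w,D_l\cup D_{l'}}\mid Z).
\]
We show that each of the three terms is $o(n)$ under $\QQ$, and then return to $\PP$.

\emph{The total correlation.} Let $\eta_p=\sum_wH(Y_w\mid Z_k,\Pi_p,\omega_k)$. This is non-increasing in $p$, and $\eta_0=O(n)$. So we can choose $p\le\sqrt n$ with $\eta_p-\eta_{p+1}=O(\sqrt n)$. Under $\QQ$, the restrictions of $\omega_k$ to the intervals $J_w$ are independent of each other and of the earlier streams, $Z_k$ and $\Pi_p$. For the purpose of predicting $Y_w$, the restriction of $\omega_k$ to $J_0\cup\dots\cup J_{w-1}$ together with $Y_0,\dots,Y_{w-1}$ is therefore distributed as part of one more probe. Hence
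\[
H(Y_w\mid Z_k,\Pi_p,\omega_k,Y_0,\dots,Y_{w-1})\ge H(Y_w\mid Z_k,\Pi_{p+1},\omega_k).
\]
Summing over $w$ gives $\TC((Y_w)_w\mid Z_k,\Pi_p,\omega_k)\le\eta_p-\eta_{p+1}$. By the same independence, the left side equals $\TC((Y_w,\tau_{k,J_w})_w\mid Z)$, which is at least $\TC((Y_w)_w\mid Z)$.

\emph{The blocks.} Condition also on $\omega_1,\dots,\omega_{k-1}$, which can only increase the deficiency. Under $\QQ$ the timing $\tau_{k,J_w}$ remains uniform. By \eqref{e:regular}, outside an event of probability $O(n^{-20})$ Lemma~\ref{L:one}(a) applies on $J_w$ with $\alpha\le e^{-h/2}$. By the choice of the blocks, $\Delta(Y_{w,D_l\cup D_{l'}}\mid Z)=O(1)$.

\emph{The classes.} Fix $1\le w\le K$ and a class $U$. For $i\in U\cap[k-1]$ let
\[
\cG_i=\sigma\big(Z_k^-,(\tau_j)_{j\in U,\,j<i}\big),\qquad\cG_i^+=\cG_i\vee\sigma(\cU,\Pi_p).
\]
On the original probability space, let $s_1$ be the surprisal of $\tau_{i,J_w}$ given $\cF$ and $(\tau_j)_{j\in U\setminus\{i\}}$. Let $s_2$ and $s_3$ be its surprisals given $\cG_i$ and $\cG_i^+$. If $i\in B$, then $J_w$ contains a hidden leaf, so $s_1\ge\eps h/2$. The $\sigma$-field defining $s_1$ contains $\cG_i$, so $\EE e^{s_1-s_2}\le1$. By \eqref{e:plus},
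\[
\EE(s_2-s_3)_+\le I(\tau_i;\cU,\Pi_p\mid\cG_i)+1 .
\]
By the chain rule, these mutual informations sum over $i$ to at most $Nm+p(K+2)N\log|\Gamma|=O(n^{3/2})$. Markov's inequality gives
\begin{equation}\label{e:surprisal}
\sum_{i\in U\cap[k-1]}\PP[i\in B,\ s_3<\eps h/4]\le Ne^{-\eps h/8}+O(n^{3/2}/h)=O(\sqrt n).
\end{equation}
These events do not involve $\omega_k$, so they have the same probabilities under $\QQ$.

Now work under $\QQ$. Condition on $\cG_i^+$, and suppose that $S_i$ satisfies \eqref{e:regular} on $J_w$. Let $\beta$ be the conditional probability that $s_3<\eps h/4$. If $\beta\le1/2$, condition further on $s_3\ge\eps h/4$. The law of $\tau_{i,J_w}$ then has atoms at most $2e^{-\eps h/4}$. By \eqref{e:near}, two independent samples from it are far with probability $1-o(1)$, since $(\log n)^{C_1M}=e^{o(n)}$. Apply Lemma~\ref{L:two}, with the skeleton of index $i$ and the independent stream $\omega_k$, and then \eqref{e:coll}. This shows that $g_{ik}(J_w)$ has deficiency $o(1)$ given $\omega_k$. By convexity, without the further conditioning its deficiency is at most $2\beta\log|G|+o(1)$. This bound is trivially true if $\beta>1/2$.

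Together, $\cG_i^+$ and $\omega_k$ determine $Z$ and all $g_{jk}(J_w)$ with $j\in U$, $j<i$. The chain rule and \eqref{e:surprisal} now give $\Delta(Y_{w,U}\mid Z)=o(n)$.

\emph{Return to $\PP$.} Let $\lambda=(2m/\eps+1)/\eps$. By \eqref{e:plus}, the event $\{d\PP/d\QQ\le e^\lambda\}$ has $\PP$-probability at least $1-\eps$. Let $\PP'$ be $\PP$ conditioned on it. Then $\PP'\le2e^\lambda\QQ$, so $\QQ$ is a mixture of $\PP'$, with weight $e^{-\lambda}/2$, and some other law. Conditioning on the bit that selects the component increases each of the boundedly many non-negative terms of $\cE$ by at most $\log2$. Hence $\cE=o(n)$ under $\PP'$ as well.

Apply Lemma~\ref{L:amplify} under $\PP'$, conditionally on $Z$, and take expectations. We get
\[
\Delta(Y_K\cdots Y_1\mid Z,Y_0,Y_{K+1})\le\Delta(Y_K\cdots Y_1\mid Z)+\cE\le\eps N+o(n).
\]
The colouring $X_{k,B_k}$ is obtained by applying $Y_{K+1}(Y_K\cdots Y_1)Y_0$ to the initial one, and $G$ is transitive on $\Sigma$. So $\Delta(X_{k,B_k}\mid Z)\le\eps N+o(n)$ under $\PP'$.

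Conditioning also on $\tau_{k,J}$ increases the deficiency by at most the entropy of $\tau_{k,J}$. By \eqref{e:regular} and $\PP'\le2e^\lambda\QQ$, this is at most $(18+o(1))L/K\le C\eps n$. Dropping the probes, we obtain \eqref{e:row} under $\PP'$. By convexity, passing from $\PP'$ to $\PP$ costs at most $2\kappa\eps N$. This proves the claim.

\emph{Step 4: summing over the particles.} Define a reference law for $(\omega_0,\cA,\cU,S,\tau_\cA,X)$ as follows. The triple $(\omega_0,\cA,\cU)$ has its true law. Given it, the skeletons are independent, with their conditional laws given $\omega_0$ alone. Given all these, $\tau_\cA$ and $X$ are independent and uniform.

The relative entropy of the true law with respect to this one is at least $\Delta(X,\tau_\cA\mid S,\cA,\cU)$. Expand it by the chain rule, revealing $(S_k,\tau_{\cA,k})$ and then $X_{k,[k-1]}$ for $k=1,\dots,N$. The first of these contributes at most $\iota_k$, and the second at most $\Delta(X_{k,[k-1]}\mid Z_k,\omega_k)$. Use \eqref{e:row} where it applies, and the trivial bound $2\kappa N$ for the other $\eps N$ values of $k$. With \eqref{e:order} and $h\ge\kappa N/m$ this gives
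\[
\Delta(X,\tau_\cA\mid S,\cA,\cU)\le2\kappa\sum_k\EE\big|[k-1]\setminus B_k\big|+C\eps n^2\le h\,\EE|\cA|+C'\eps n^2 .
\]
On the other hand, by \eqref{e:regular} and \eqref{e:recover},
\[
\Delta(X,\tau_\cA\mid S,\cA,\cU)\ge\Delta(X\mid S)+\Delta(\tau_\cA\mid X,S,\cA)\ge\Delta(X\mid S)+(1-\eps)h\,\EE|\cA|-o(n^2).
\]
Since $h\,\EE|\cA|\le18LN\le Cn^2$, the last two displays prove the theorem.
\end{proof}

\section{Proof of cutoff: Theorem~\ref{T:cutoff}}

\begin{proof}[Proof of Theorem~\ref{T:cutoff}]
Fix $\delta\in(0,1)$. After $(1-\delta)t_n$ steps the scramble is supported on at most $(9n)^{(1-\delta)t_n}=o(|\cX|)$ configurations, by \eqref{e:product}. This proves the lower bound.

For the upper bound, return to $N=\lfloor n/2\rfloor-1$ and fix any initial configuration. Run the graphical construction for a first phase of length $L=\lceil(1+\delta)\kappa N/18\rceil$ and a second phase of length $L'=\lceil\delta N\rceil$. The expected total number of moves is $9n(L+L')/\log n=(1+O(\delta))t_n$. Let $T$ be its integer part. We show that after $T$ steps the scramble is at distance $o(1)$ from uniform. As before, $X$ and $S$ refer to the first phase.

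\emph{Most particles have a small deficiency given all the others.} Write $V_k=[N]\setminus\{k\}$. We claim that
\begin{equation}\label{e:fullrow}
\sum_{k=1}^N\Delta(X_{k,V_k}\mid X_{V_k},S)=o(n^2).
\end{equation}
Take $P\subseteq[N]$ with $|P|\le\delta N$. For each $k\in P$ add a new index $k'$ with an independent stream. For $i\in V_k$, start the pair $\{i,k'\}$ in the same colouring as $\{i,k\}$, and start the other new pairs arbitrarily. Theorem~\ref{T:entropy} applies to the enlarged system. Expand its deficiency by the chain rule over the indices, with the new ones last. The term of $k'$ is at least the deficiency of $X_{k',V_k}$ given $X_{V_k}$ and the skeletons of $V_k\cup\{k'\}$. This equals the $k$th term of \eqref{e:fullrow}. Covering $[N]$ by $O(1/\delta)$ such sets $P$ proves the claim.

Define the set of exceptional indices
\[
E:=\big\{k:\ \PP[X_{k,V_k}\mid X_{V_k},S]>e^{\delta N}|\Sigma|^{-(N-1)}\big\},
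\]
where the conditional probability is evaluated at the actual value of $X_{k,V_k}$. By \eqref{e:fullrow}, \eqref{e:plus} and Markov's inequality, $\EE|E|=o(n)$. So there is a sequence $\eps_n\to0$ such that the event $\mathcal O=\{|E|\le\eps_nN\}$ has probability $1-o(1)$.

List the indices in $E$ first and the others afterwards, each in increasing order. Let $V(k)$ be the set of predecessors of $k$. Call $k$ \emph{heavy} if
\[
\PP[X_{k,V(k)}\mid X_{V(k)},S,E]>e^{2\delta N}|\Sigma|^{-|V(k)|}.
\]
On $\mathcal O$ no $k\in E$ is heavy, because $|\Sigma|^{|E|}\le e^{2\delta N}$. Now fix a possible value $E_0$ of $E$ and an index $k\notin E_0$. Given $X_{V_k}$ and $S$, at most a fraction $e^{-2\delta N}$ of the values of $X_{k,V_k}$ make $k$ heavy with $E=E_0$. Each of these values has conditional probability at most $e^{\delta N}|\Sigma|^{-(N-1)}$, since $k\notin E$. There are $e^{o(n)}$ sets $E_0$ of size at most $\eps_nN$, so
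\begin{equation}\label{e:heavy}
\PP[\mathcal O,\ k\text{ is heavy}]\le e^{-\delta N+o(n)}\qquad\text{for every }k.
\end{equation}

\emph{The second phase.} Condition on $(S,E)$ and suppose that $\mathcal O$ holds. This determines the frame and the clusters of type $\{k\}$ at the end of the first phase. Let $\nu_k$ be the number of moves of index $k$ in the second phase. We apply \eqref{e:hybrid} to the following sequence. First come $\nu_0$ and the final colouring of the frame. Then, for each $k$ in the above order, come
\begin{enumerate}[(i)]
\item the number $\nu_k$,
\item the final colouring of the clusters of type $\{k\}$,
\item the final colouring of the pairs $\{i,k\}$ with $i\in V(k)$.
\end{enumerate}
The target law $\mu_j$ is the true Poisson law for each $\nu_k$, and uniform for the colourings.

For (i)--(iii) we condition on $X_{V(k)}$ and on the second-phase streams of $0$ and of $V(k)$. Item (i) is independent of these and contributes nothing. For (ii) we also condition on the times of the moves of index $k$ in the second phase. By Lemma~\ref{L:thin} it contributes at most $n^{-10}$, as does the frame.

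For (iii) we condition instead on the second-phase skeleton of $k$. By \eqref{e:regular}, with probability at least $1-n^{-20}$ Lemma~\ref{L:one} applies with $\alpha\le e^{-17\delta N}$. Let $\beta$ be the conditional probability that $k$ is heavy. If $\beta\le1/2$, then after removing the heavy values the colouring $X_{k,V(k)}$ satisfies the hypothesis of Lemma~\ref{L:one}(b) with $A=2e^{2\delta N}$. In all cases, (iii) therefore contributes at most $2\,\EE\beta+2n^{-10}$.

Let $\nu$ and $\nu'=\sum_k\nu_k$ be the numbers of moves in the two phases, and note that $\nu$ is determined by $S$. Let $\hat X$ be the final configuration. Sum the above errors and average over $(S,E)$, using \eqref{e:product} and \eqref{e:heavy}. For every $\mathcal Y\subseteq\cX$ we obtain
\[
\big|\PP[\mathcal O,\ \nu+\nu'=T,\ \hat X\in\mathcal Y]-u(\mathcal Y)\,\PP[\mathcal O,\ \nu+\nu'=T]\big|\le n^{-8}.
\]
Now $\PP[\nu+\nu'=T]\ge cT^{-1/2}\ge c/n$. Moreover $\nu'$ is Poisson with mean of order $\delta T$ and is independent of the first phase, so
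\[
\PP[\mathcal O^c,\ \nu+\nu'=T]\le\PP[\mathcal O^c]\max_j\PP[\nu'=j]=o(T^{-1/2}).
\]
Hence the law of $\hat X$ given $\nu+\nu'=T$ is at distance $o(1)$ from uniform. This is the law of the scramble after $T$ steps. All the estimates are uniform in the initial configuration, and $\delta$ is arbitrary.
\end{proof}

\section{Proof of the bound for God's number: Theorem~\ref{T:god}}\label{s:god}

\begin{proof}[Proof of Theorem~\ref{T:god}]
By \eqref{e:product} and $(9n+1)^{\God(n)}\ge|\cX|$, we have $\God(n)\ge(1-O(1/\log n))t_n$. For the upper bound, fix $x,y\in\cX$. We build a word taking $x$ to $y$ out of a prefix, a sequence of phases and a suffix. Write $\chi=\log\log n/\log n$.

\emph{The phases.} Split $[N]$ into $K=\lceil\log^2n\rceil$ groups $A_1,\dots,A_K$ whose sizes differ by at most one, and let $V_p=A_1\cup\dots\cup A_{p-1}$. There is a phase for each $p=2,\dots,K$, and its purpose is to fix the pairs $\{i,k\}$ with $k\in A_p$ and $i\in V_p$. Let $M_p$ be the least multiple of $\lceil\log n\rceil$ with
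\[
M_p\ge(1+2C_1\chi)\,\frac{2\kappa|V_p|}{\log n}.
\]
Then $n/\log^3n\le M_p=O(n/\log n)$, and $(n^{-1}\log^{C_1}n)^{M_p}|\Sigma|^{|V_p|}\le n^{-20}$.

In phase $p$, each $k\in A_p$ follows a deterministic skeleton. It consists of $M_p/\lceil\log n\rceil$ repetitions of a tour followed by $\lceil\log n\rceil$ free cells, each free cell containing a quarter turn of index $k$. This skeleton is rich. The face moves of the tours are shared by all $k\in A_p$, and simultaneous moves of different indices are performed in any order. Each $i\in V_p$ follows an independent admissible stream consisting only of half turns, each at rate $\log^{-3}n$. The other indices are idle. The timings of the indices in $A_p$ will be chosen later.

The number of moves in free cells, over all phases, is
\[
\sum_p|A_p|M_p\le(1+O(\chi))\,\frac{2\kappa}{\log n}\cdot\frac{N^2}2\le(1+O(\chi))\,t_n .
\]
The tours contain $O(n^2/\log^2n)$ moves. The expected number of stream moves is of order at most $K\cdot N\cdot(n/\log n)\cdot\log^{-3}n=O(n^2/\log^2n)$.

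\emph{The prefix.} The effect of the phases on the frame is deterministic. So is the parity of their effect on each edge cluster, because half turns are even on every cluster. We can therefore choose a deterministic prefix of $O(n)$ moves such that, after the prefix and the phases, the frame agrees with $y$ and each edge cluster differs from $y$ by an even permutation. It consists of $O(1)$ moves of index $0$ and at most one quarter turn of each positive index.

\emph{The timings.} Fix $k\in A_p$ and $i\in V_p$. In a phase after $p$, both $i$ and $k$ follow streams. In a phase before $p$, the index $k$ is idle, so the effect on $\{i,k\}$ depends only on the order of the moves of indices $0$ and $i$. This order does not depend on any timing. Thus the colouring $x_i^k$ of $\{i,k\}$ at the start of phase $p$ is a function of the streams of the other phases. So is the colouring $y_i^k$ which the pair must have at the end of phase $p$ in order to agree with $y$ after the last phase.

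Condition on the streams of the other phases and apply Lemma~\ref{L:one}(c). With probability at least $1-6n^{-20}$, some timing of $k$ takes $x_i^k$ to $y_i^k$ for all $i\in V_p$ at once. The timings of the other indices in $A_p$ have no effect on these pairs. By a union bound over $k$ and Markov's inequality, we can fix the streams so that they contain $O(n^2/\log^2n)$ moves and every $k$ has such a timing. We use these timings.

\emph{The suffix.} The configuration now agrees with $y$ on the frame and on every pair whose indices lie in different groups. There remain $O(n+n^2/K)=O(n^2/\log^2n)$ clusters, each of which differs from $y$ by an even permutation. Lemma~\ref{L:3cycle} corrects each of them in $O(1)$ moves.

The whole word has length $(1+O(\chi))t_n$. All but $O(n^2/\log^2n)$ of its moves are quarter turns, so the bound still holds when each half turn is written as two quarter turns.
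\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Fif} Cutoff for the 15-puzzle walk. Preprint, arXiv:2612.35417, 2026.

\bibitem{DDELW} E.~D. Demaine, M.~L. Demaine, S.~Eisenstat, A.~Lubiw and A.~Winslow. Algorithms for solving Rubik's cubes. In \emph{Algorithms -- ESA 2011}, LNCS 6942, 689--700, 2011.

\bibitem{Dia} P.~Diaconis. \emph{Group Representations in Probability and Statistics}. Institute of Mathematical Statistics, 1988.

\bibitem{GLMWZ} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson and D.~Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM J. Comput.} 45, 2016.

\bibitem{Hall} P.~Hall. The Eulerian functions of a group. \emph{Quart. J. Math.} 7, 1936.

\bibitem{HKS} J.~Hermon, G.~Kozma and J.~Salez. Universality of cutoff for the exclusion process. arXiv:2609.31187, 2026.

\bibitem{HP} J.~Hermon and R.~Pymar. A direct comparison between the mixing time of the interchange process with ``few'' particles and independent random walks. arXiv:2105.13486, 2021.

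\bibitem{ILL} R.~Impagliazzo, L.~A. Levin and M.~Luby. Pseudo-random generation from one-way functions. In \emph{Proc. STOC}, 1989.

\bibitem{Lup} O.~B. Lupanov. A method of circuit synthesis. \emph{Izv. VUZ Radiofizika} 1, 1958.

\bibitem{Mon} A.~Montanari. Estimating random variables from random sparse observations. \emph{Eur. Trans. Telecommun.} 19, 2008.

\bibitem{MR} B.~Morris and A.~Raymer. Mixing time of the fifteen puzzle. \emph{Electron. J. Probab.} 22, 2017.

\bibitem{MRS} B.~Morris, P.~Rogaway and T.~Stegers. How to encipher messages on a small domain. In \emph{Proc. CRYPTO}, 2009.

\bibitem{NZ} N.~Nisan and D.~Zuckerman. Randomness is linear in space. \emph{J. Comput. System Sci.} 52, 1996.

\bibitem{OAI} OpenAI. Conditional permutations in a revealed switching environment. Preprint, github.com/openai/math, 2026.

\bibitem{QRY} Y.~Qu, T.~Rokicki and H.~Yang. Rubik's cube scrambling requires at least 26 random moves. arXiv:2410.20630, 2024.

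\bibitem{RT} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{Proc. SODA}, 2012.

\bibitem{RKDD} T.~Rokicki, H.~Kociemba, M.~Davidson and J.~Dethridge. The diameter of the Rubik's cube group is twenty. \emph{SIAM J. Discrete Math.} 27, 2013.

\bibitem{Sal} D.~Salkinder. $n\times n\times n$ Rubik's cubes and God's number. arXiv:2112.08602, 2021.

\bibitem{Shang} C.~Shang. Mixing time and logarithmic Sobolev inequalities for the torus shuffle. arXiv:2611.29602, 2026.

\bibitem{Tao} T.~Tao. Sumset and inverse sumset theory for Shannon entropy. \emph{Combin. Probab. Comput.} 19, 2010.

\end{thebibliography}

\end{document}
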